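\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tset}{\mathcal{T}}

\title{Cacti with Larger Blocks and a Better-than-Half\\ Approximation for Maximum Planar Subgraph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{$k$-cactus} is a graph whose blocks have at most $k$ vertices. Chalermsook, Schmid and Uniyal proved that every plane graph has a $3$-cactus containing $\frac16$ of its triangular faces. We show that for a constant $k=k(\eps)$ this fraction rises to $\frac12-\eps$, and that $\frac12$ is best possible. The decomposition behind the bound gives three polynomial-time algorithms for arbitrary input graphs: (i) a randomized $0.277$-approximation for Maximum Planar Triangles, improving on $\frac16$; (ii) a randomized $0.523$-approximation for Maximum Planar Subgraph, improving on $\frac49+\frac1{747}<0.446$; and (iii) a deterministic $(\frac12-\eps)$-approximation for Maximum Weight Planar Subgraph, improving on $\frac{25}{72}<0.348$. The first two round a linear program, and the third is a local search.
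\end{abstract}

\section{Introduction}

Graphic matroid parity has long been the main tool for finding dense planar subgraphs. It computes, in any graph, a cactus subgraph with as many triangles as possible~\cite{Lov}. The best known application is \emph{Maximum Planar Subgraph} (MPS), which asks for a planar subgraph with the most edges. A spanning tree has ratio $\frac13$, and C\u{a}linescu, Fernandes, Finkler and Karloff~\cite{CFFK} showed that an optimal cactus has ratio $\frac49$. More than 25 years later, C\u{a}linescu and Uniyal~\cite{CU} reached $\frac49+\frac1{747}$ by improving that cactus locally. With edge weights, the best known ratio is $\frac13+\frac1{72}$, due to C\u{a}linescu, Fernandes, Karloff and Zelikovsky~\cite{CFKZ}.

In \emph{Maximum Planar Triangles} (MPT)~\cite{CS}, one looks for a subgraph and a planar drawing of it with the most triangular faces. Write $f_3(G)$ for the number of triangular faces of a plane graph $G$. The main theorem of Chalermsook, Schmid and Uniyal~\cite{CSU} says that some cactus in $G$ contains $\frac16f_3(G)$ of them. This gives a $\frac16$-approximation for MPT, and we know of no later improvement. They also show that the constant $\frac16$ is tight, so a better bound requires a richer class of subgraphs.

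\subsection{Our Results}

Call a graph a \emph{$k$-cactus} if each of its blocks has at most $k$ vertices. For a plane graph $G$, let $\beta_k(G)$ be the largest number of triangular faces of $G$ whose boundaries lie in one $k$-cactus subgraph. In this notation, \cite{CSU} proves $\beta_3(G)\ge\frac16f_3(G)$. Blocks of constant size almost triple this bound.

\begin{theorem}\label{thm:ext}
For every $\eps>0$ there is a $k$ such that $\beta_k(G)\ge(\frac12-\eps)f_3(G)$ for every plane graph $G$. No fixed $k$ achieves a constant larger than $\frac12$.
\end{theorem}

Matroid parity does not handle these larger blocks. Our main result is that the structure behind Theorem~\ref{thm:ext} can nevertheless be used algorithmically.

\begin{theorem}\label{thm:main}
There are randomized polynomial-time algorithms with expected approximation ratio at least $0.277$ for MPT and at least $0.523$ for MPS.
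\end{theorem}

\begin{theorem}\label{thm:weight}
For every fixed $\eps>0$, a deterministic polynomial-time local search finds, in any graph with nonnegative edge weights, a planar subgraph of weight at least $\frac12-\eps$ times the optimum. Its output is a $k$-cactus, with $k$ depending only on $\eps$.
\end{theorem}

These results answer several questions raised in~\cite{CSU}.
\begin{enumerate}
\item The ratio $\frac16$ for MPT can be beaten.
\item Linear programming can beat the ratio $\frac13$ for MPS. It even passes $\frac12$, which no algorithm that outputs blocks of bounded size can do (Section~\ref{sec:strength}).
\item Local search alone beats $\frac49$, even with weights. Our moves are larger than the triangle and diamond swaps proposed in~\cite{CSU}, and we make no claim about those.
\end{enumerate}
The exponents in all three running times are very large constants.

\paragraph{Related work:}
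MPS is APX-hard~\cite{CFFK}, and MPT is NP-hard~\cite{CS}. Blocks in which many vertices attach to one pair were used for series-parallel subgraphs in~\cite{spruce}, under the name \emph{spruces}. We attach whole planar pieces to the pair instead. In property testing, outerplanar graphs have been cut into small pieces that each see at most one vertex of high degree~\cite{BKN,PY}. Our decomposition is a weighted planar counterpart with two such vertices.

\subsection{Overview of Techniques}

We first show that, up to an $\eps$ fraction of its edge weight, a planar graph consists of parts of constant size, each attached to at most two \emph{anchors}. Keeping the better anchor of each part gives Theorem~\ref{thm:ext}.

An input graph has only polynomially many candidate parts, so a linear program can pack them fractionally. Selecting whole parts would lose a factor that grows with their size. Instead, the parts compete for individual vertices, and each keeps whatever it wins. An edge or triangle that needs $j$ vertices then survives with probability about $1/j$ times its fractional value. This is the rounding of Kleinberg and Tardos~\cite{KT}, as used for hypergraph valuations by Abraham, Babaioff, Dughmi and Roughgarden~\cite{ABDR}. We implement it with exponential clocks, as in~\cite{BNS}. What is particular to our setting is the treatment of anchors. They are so few that they can be exempted from the competition, but a part may use both of its anchors only if planarity is preserved. We therefore hold two rounds: a short one for parts whose anchor pair lies in a random forest, and a second in which each part gives up one anchor.

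With weights, the anchors need not be few. There we use a local search guided by a potential and a witness forest, following the approach of Traub and Zenklusen~\cite{TZ} to Steiner trees.

\paragraph{Organization of the paper:}
Section~\ref{sec:overview} states the main steps and derives Theorem~\ref{thm:main} and the lower bound of Theorem~\ref{thm:ext} from them. Sections~\ref{sec:dec}--\ref{sec:round} prove these steps. Section~\ref{sec:local} proves Theorem~\ref{thm:weight}, and Section~\ref{sec:strength} gives the tight examples.

\section{Overview of the Proof}\label{sec:overview}

Graphs are simple unless stated otherwise, and drawings are on the sphere. A face is \emph{triangular} if its boundary is a $3$-cycle. We write $w(H)$ for the total edge weight of $H$. We write $\mu(H)$ for the dimension of its cycle space, that is, $|E(H)|-|V(H)|$ plus the number of components. We use the standard fact that the edges of a planar graph split into three forests.

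\subsection*{Step 1: Small Parts with Two Anchors}

An \emph{anchored $k$-partition} of a graph $H$ is an ordered partition $A_1,\dots,A_r$ of $V(H)$, together with sets $R_i\subseteq A_1\cup\dots\cup A_{i-1}$, such that:
\begin{itemize}
\item $H[A_i]$ is connected and $|A_i|\le k$;
\item $|R_i|\le2$, and each vertex of $R_i$ has a neighbor in $A_i$.
\end{itemize}
The vertices of $R_i$ are the \emph{anchors} of $A_i$. The part $A_i$ \emph{owns} the edges with one end in $A_i$ and the other in $A_i\cup R_i$. An edge has at most one owner, and it is \emph{lost} if it has none.

\begin{theorem}[Decomposition]\label{thm:dec}
For every $\eps\in(0,1)$ there is a $K$ with the following property. Every planar graph $H$ with positive edge weights has, for some $k\le K$, an anchored $k$-partition whose lost edges weigh at most $\eps w(H)$. If all weights are $1$, then in addition $|\bigcup_iR_i|\le\eps|E(H)|/k$.
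\end{theorem}

\subsection*{Step 2: Pages}

A \emph{$k$-page} $c$ of a graph $G$ consists of:
\begin{itemize}
\item a \emph{body} $A_c\subseteq V(G)$ with $1\le|A_c|\le k$;
\item a \emph{spine} $R_c$, which is a pair of distinct vertices outside $A_c$;
\item a set $E_c$ of edges of $G$, each with one end in $A_c$ and the other in $A_c\cup R_c$;
\item a set $T_c$ of triangles formed by edges of $E_c$.
\end{itemize}
We require that the graph $(A_c\cup R_c,\,E_c\cup\{R_c\})$ has a drawing in which every triangle of $T_c$ bounds a face. The spine need not be an edge of $G$, and its ends may be auxiliary vertices outside $G$. Every triangle of $T_c$ has two or three vertices in the body.

Let $V^+(G)$ consist of $V(G)$, an auxiliary vertex $v^*$ for each $v\in V(G)$, and two more auxiliary vertices $o,o^*$. A family of pages is \emph{compatible} if the bodies are pairwise disjoint and no body meets any spine. Its \emph{spine graph} has the distinct spines as edges.

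\begin{lemma}[Gluing]\label{lem:glue}
If a compatible family has a forest as its spine graph, then the graph formed by $\bigcup_cE_c$ has a drawing with at least $\sum_c|T_c|$ triangular faces.
\end{lemma}

\begin{lemma}[Page lemma]\label{lem:page}
For every $\eps\in(0,1)$ there are $K$ and $m_0\ge1/\eps$ with the following property. Let $H$ be a plane graph with $m\ge m_0$ edges, and let $\tset$ be a set of triangular faces of $H$. For some $k\le K$ there is a compatible family of $k$-pages of $H$, with spines in $V^+(H)$ and all $T_c\subseteq\tset$, such that
\[
\sum_c|E_c|\ge m-\eps m,\qquad\sum_c|T_c|\ge|\tset|-\eps m,
\]
and the spine graph is planar with at most $\eps m/k$ edges.
\end{lemma}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:ext}]
Assume $\eps<\frac12$, and take $K,m_0$ from Lemma~\ref{lem:page} for the parameter $2\eps/3$. Let $\tset$ be the set of triangular faces of $G$, and let $H$ be the union of their boundaries. It has $m\le3f_3(G)$ edges. If $m<m_0$, then $H$ itself is a $2m_0$-cactus.

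Otherwise apply the lemma. No triangle of a page contains both ends of its spine. So in each page $c$ we can delete the edges at one end of the spine and keep at least half of $T_c$. Now every edge has an end in a body, and every body has at most one outside neighbor. Hence the union is a $(K+1)$-cactus. It contains at least $\frac12(f_3(G)-\frac23\eps m)\ge(\frac12-\eps)f_3(G)$ members of $\tset$.
\end{proof}

\subsection*{Step 3: A Linear Program over Pages}

Let $G=(V,E)$ be any graph with $n$ vertices. Introduce a variable $z_R\ge0$ for each pair $R\subseteq V^+(G)$, and a variable $x_c\ge0$ for each $k$-page with such a spine. Put
\[
\ell_{v,R}=\sum_{c:\ v\in A_c,\ R_c=R}x_c .
\]
Let $\mathcal F$ be the convex hull of the incidence vectors of forests in the complete graph on $V^+(G)$. The polytope $P_k$ is defined by
\begin{equation}\label{eq:lp}
\sum_R\ell_{v,R}\le1\quad\text{for all }v\in V,\qquad
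\ell_{v,R}\le z_R\quad\text{for all }v,R,\qquad
z/3\in\mathcal F.
\end{equation}
For fixed $k$, the pages and their drawings can be listed in polynomial time. Since $\mathcal F$ is a matroid polytope, it has a polynomial-time separation algorithm, so we can optimize linear functions over $P_k$. Write
\[
e(x)=\sum_cx_c|E_c|,\qquad t(x)=\sum_cx_c|T_c|,\qquad|z|=\sum_Rz_R.
\]

\begin{theorem}[Rounding]\label{thm:round}
Fix $k$ and $\eta\in(0,1)$. Given $(x,z)\in P_k$, we can sample in polynomial time\footnote{We allow sampling of exponential random variables. Using polynomially many bits instead changes the output distribution by an exponentially small amount, which the slack in Theorem~\ref{thm:main} absorbs.} a subgraph $J$ of $G$, with a planar drawing, such that
\begin{align}
\Ex[f_3(J)]&\ge(1-\eta)\tfrac{809}{2916}\,t(x)-\tfrac{9k}{\eta}|z|,\label{eq:tri}\\
\Ex[\mu(J)]&\ge(1-\eta)\Bigl(\tfrac{121}{1458}\,e(x)+\tfrac{631}{2916}\,t(x)\Bigr)-\tfrac n9-1-\tfrac{9k}{\eta}|z|.\label{eq:cyc}
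\end{align}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small rational $\eta>0$, and take $K,m_0$ from Lemma~\ref{lem:page} for $\eps=\eta^2$. For each $k\le K$, maximize over $P_k$ the right side of~\eqref{eq:tri} for MPT, or of~\eqref{eq:cyc} for MPS, and round the solution. Also try all solutions with fewer than $m_0$ edges, and return the best solution found. We may thus assume that the optimal solution $H$ considered below has $m\ge m_0$ edges.

Apply Lemma~\ref{lem:page} to $H$ and all its triangular faces. Let $x$ and $z$ be the incidence vectors of the resulting pages and spines. The spine graph splits into three forests, so $(x,z)\in P_k$. Moreover,
\[
e(x)\ge m-\eta^2m,\qquad t(x)\ge f_3(H)-\eta^2m,\qquad\tfrac{9k}\eta|z|\le9\eta m .
\]
All constants hidden in $O(\eta)$ below are absolute.

For MPT, choose $H$ with every edge on a triangular face, so that $m\le3f_3(H)$. By~\eqref{eq:tri}, the expected ratio is at least $\frac{809}{2916}-O(\eta)$, and $\frac{809}{2916}>0.2774$.

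For MPS, we treat the components of $G$ separately, so assume $G$ is connected. Then $H$ is connected and spanning. It has $m-n+2$ faces, and its non-triangular faces have length at least $4$. Hence $2m\ge4(m-n+2)-f_3(H)$, which gives $f_3(H)\ge2m-4n$. After rounding, the algorithm regards $J$ as spanning and adds edges of $G$ between components until it is connected. The result is planar and has $n-1+\mu(J)$ edges. By~\eqref{eq:cyc} and $m\ge\eta^{-2}$, its expected size is at least
\[
\tfrac89n+\tfrac{121}{1458}m+\tfrac{631}{2916}(2m-4n)-O(\eta)m
=\tfrac{17}{729}n+\tfrac{376}{729}m-O(\eta)m.
\]
Since $n\ge m/3$, the ratio is at least $\frac{1145}{2187}-O(\eta)$, and $\frac{1145}{2187}>0.5235$. A small enough $\eta$ gives both claims.
\end{proof}

\section{Decomposition into Small Parts (Proof of Theorem~\ref{thm:dec})}\label{sec:dec}

We use the following form of the Klein--Plotkin--Rao theorem.

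\begin{theorem}[\cite{KPR}]\label{thm:kpr}
For every $\delta>0$ there is an integer $d\ge1$ with the following property. From any planar graph $L$ with nonnegative edge weights, one can delete edges of total weight at most $\delta w(L)$ so that any two vertices that remain in one component are joined in $L$ by a path with at most $d$ edges.
\end{theorem}

Let $\delta=\eps/28$ and take the corresponding $d$. Let $W(v)$ be the total weight of the edges at $v$, and let $W(A)=\sum_{v\in A}W(v)$. Thus $W(V(H))=2w(H)$. The \emph{ratio} of an edge $uv$ is the larger of $W(u)/W(v)$ and $W(v)/W(u)$.

\paragraph{Finding a gap:}
Define
\[
\kappa(\Delta)=(\lceil\Delta/\delta\rceil+1)^d,\qquad\Delta_0=1,\qquad
\Delta_{i+1}=\kappa(\Delta_i)\Delta_i^d/\delta,\qquad K=\kappa(\Delta_{\lceil1/\delta\rceil}).
\]
The intervals $(\Delta_i,\Delta_{i+1}]$ are disjoint. So for some $i<\lceil1/\delta\rceil$, the edges with ratio in $(\Delta_i,\Delta_{i+1}]$ weigh at most $\delta w(H)$. Call them \emph{middle} edges, and put $\Delta=\Delta_i$ and $k=\kappa(\Delta)\le K$. Every other edge is either \emph{short}, with ratio at most $\Delta$, or \emph{long}, with ratio greater than $k\Delta^d/\delta$.

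\paragraph{The parts:}
Call a short edge $uv$ \emph{light} if $w(uv)\le\delta\min\{W(u),W(v)\}$. Orient $H$ with outdegree at most $3$, and charge each light edge to its tail. This shows that the light edges weigh at most $3\delta W(V(H))=6\delta w(H)$.

Let $L$ be the spanning subgraph formed by the short edges that are not light. An edge of $L$ at $v$ weighs more than $\delta W(v)/\Delta$, so $L$ has maximum degree at most $\Delta/\delta$. Apply Theorem~\ref{thm:kpr} to $L$, and let the parts be the vertex sets of the resulting components. Each part $A$ lies within distance $d$ in $L$ of any of its vertices. Therefore $|A|\le k$, and $W(A)\le k\Delta^dW(a)$ for every $a\in A$.

\paragraph{The anchors:}
Call $v$ an \emph{upper neighbor} of a part $A$ if there is a long edge $av$ with $a\in A$ and $W(v)>W(a)$. In that case
\begin{equation}\label{eq:upper}
W(v)>k\Delta^dW(a)/\delta\ge W(A)/\delta .
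\end{equation}
Order the parts by nonincreasing $W(A)$. By~\eqref{eq:upper}, every upper neighbor of $A$ lies in a strictly earlier part. Call $A$ \emph{crowded} if it has at least three upper neighbors. A crowded part gets no anchors, and every other part gets its upper neighbors as anchors. This is an anchored $k$-partition.

For unit weights, \eqref{eq:upper} shows that every anchor has degree greater than $k/\delta$. So there are at most $2\delta|E(H)|/k$ anchors, as required.

\paragraph{The crowded parts:}
Contracting all parts leaves a planar graph, so we can color the parts with five colors such that adjacent parts differ. Let $\mathcal A$ be any family of crowded parts of one color, and let $N$ be the set of their upper neighbors. No vertex of $N$ lies in a part of that color. Contracting the members of $\mathcal A$ therefore yields a simple bipartite planar graph between $\mathcal A$ and $N$ with at least $3|\mathcal A|$ edges. Hence $3|\mathcal A|\le2(|\mathcal A|+|N|)$, that is, $|\mathcal A|\le2|N|$.

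By Hall's theorem, we can assign each crowded part to one of its upper neighbors so that a vertex receives at most two parts of each color, and so at most ten in all. By~\eqref{eq:upper},
\[
\sum_{A\text{ crowded}}W(A)\le10\delta\,W(V(H))=20\delta w(H).
\]
A lost edge is a middle edge, a light edge, an edge deleted by Theorem~\ref{thm:kpr}, or a long edge with an end in a crowded part. The lost weight is thus at most $(1+6+1+20)\delta w(H)=\eps w(H)$.\qed

\section{Pages (Proofs of Lemmas~\ref{lem:glue} and~\ref{lem:page})}\label{sec:pages}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
Take the drawing of a page $c$ together with its spine. No triangle of $T_c$ uses the spine, so none of them bounds a face incident with the spine. Remove from the sphere a thin open lens around the interior of the spine. What remains is a closed disc with the two ends of the spine on its boundary. It contains $E_c$ and a face bounded by each triangle of $T_c$.

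Now draw the spine forest. Replace each of its edges $R$ by the discs of all pages with spine $R$, placed side by side in a narrow lens. By compatibility, the pages share only spine vertices, so this is a drawing of their union. Nothing is added inside a disc, so the chosen faces remain faces.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:page}]
Put $\eps'=\eps/38$. Apply Theorem~\ref{thm:dec} with $\eps'$ and unit weights, and let $m_0=\lceil K/\eps'\rceil$. As $m>3$, distinct triangular faces have distinct boundaries, and we identify a face with its boundary. Let $X$ be the set of all anchors and put $\xi=\eps'm/k$. Then $|X|\le\xi$ and $\xi\ge1$.

First discard the at most $|X|$ parts that meet $X$. Each remaining part with two anchors contains the interior of a path between them. So the distinct anchor pairs of the remaining parts form a planar graph on $X$. In particular, there are at most $3|X|+|X|+1\le5\xi$ distinct anchor sets. Next discard each remaining part whose anchor set is not shared by another remaining part. In total we have discarded at most $6\xi$ parts. The edges owned by a part form a planar graph on at most $k+2$ vertices, so there are at most $3k$ of them. Hence the surviving parts own all but at most $\eps'm+18k\xi=19\eps'm$ edges.

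We turn each surviving part $A$, with anchor set $R$, into a page $c$ with body $A$. Let $E_c$ be the set of edges it owns, and let $T_c$ consist of the members of $\tset$ with all three edges in $E_c$. Keep the drawing inherited from $H$. To draw the spine, take another part $A'$ that avoids $X$ and has anchor set $R$.
\begin{itemize}
\item If $R=\{u,v\}$, the spine is $uv$, drawn along a $u$--$v$ path with its interior in $A'$.
\item If $R=\{u\}$, the spine is $uu^*$, drawn along an edge from $u$ to $A'$.
\item If $R=\emptyset$, the spine is $oo^*$, drawn in a small neighborhood of a vertex of $A'$.
\end{itemize}
In each case the spine crosses no edge of $E_c$ and enters no face of $T_c$. So $c$ is a page. The family is compatible because the bodies avoid $X$. Its spine graph is a planar graph on $X$ with some pendant or isolated edges added. It is therefore planar, and it has at most $5\xi\le\eps m/k$ edges.

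Finally, consider a member of $\tset$ all of whose edges lie in pages. No edge of a page has both ends in $X$, so the triangle has two vertices outside $X$. The edge joining them lies inside one body. All three edges then have an end in this body, so all three belong to its page. Thus a member of $\tset$ is missing from $\bigcup_cT_c$ only if one of its edges is missing from $\bigcup_cE_c$. An edge lies on at most two faces, so at most $38\eps'm=\eps m$ members are missing.
\end{proof}

\section{Rounding in Two Rounds (Proof of Theorem~\ref{thm:round})}\label{sec:round}

We need the following special case of a theorem of Chekuri, Vondr\'ak and Zenklusen.

\begin{theorem}[{\cite[Theorem 1.1]{CVZ}}]\label{thm:cvz}
Given $y\in\mathcal F$, one can sample in polynomial time a forest $F$ such that $\Pr[R\in F]=y_R$ for all $R$, and $\Pr[R,R'\in F]\le y_Ry_{R'}$ for all $R\ne R'$.
\end{theorem}

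Ignore pages with $x_c=0$ and pairs with $z_R=0$. A \emph{clock of rate $\lambda$} rings at an exponentially distributed time with parameter $\lambda$, and never rings if $\lambda=0$. All clocks are independent.

\subsection{The Algorithm}

\paragraph{Round 1:}
Sample $F$ by Theorem~\ref{thm:cvz} with $y=z/3$. For each $R\in F$, give each page $c$ with spine $R$ a clock of rate $x_c/z_R$. For each $R\in F$ and $v\in V$, add a \emph{blocking clock} of rate $1-\ell_{v,R}/z_R$. The \emph{clocks of $(v,R)$} are this blocking clock and the clocks of the pages $c$ with $R_c=R$ and $v\in A_c$. Their rates sum to $1$.

If the first clock of $(v,R)$ to ring belongs to a page $c$, and it rings by time $s=\ln\frac32$, then $c$ \emph{claims} $v$ at that time. A vertex may be claimed under several spines. It is won by the page that claims it first.

\paragraph{Round 2:}
This round uses fresh randomness. \emph{Open} each pair $R$ independently with probability $\zeta_R=\min\{1,z_R/\eta\}$. Give each page $c$ with an open spine a clock of rate $x_c/\zeta_{R_c}$. Each vertex not claimed in Round~1 is won by the first such page to ring among those whose body contains it, if there is one.

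\paragraph{Output:}
For each round and each page, form a copy of the page restricted to its spine and the vertices it won in that round. In each Round~2 copy, choose one end of the spine uniformly at random, delete the edges and triangles at that end, and replace the end by a new auxiliary vertex.

Let $Y$ be the set of ends of all pairs that are in $F$ or are open. As a final \emph{cleanup}, delete the vertices of $Y$ from all bodies, together with the edges and triangles that use them as body vertices. Discard copies with an empty body.

The remaining copies form a compatible family of pages. Their spine graph is a subgraph of $F$ together with edges that each have a new leaf as an end, so it is a forest. Let $J$ be the graph formed by their edges, drawn as in Lemma~\ref{lem:glue}.

\subsection{Survival Probabilities}

For $j=1,2,3$ let $\alpha_j=\frac13\int_0^{1/3}(1-b)^{j-1}(1-\frac{jb}3)\,db$. Explicitly,
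\[
\alpha_1=\tfrac{306}{2916},\qquad\alpha_2=\tfrac{242}{2916},\qquad\alpha_3=\tfrac{195}{2916}.
\]

\begin{lemma}\label{lem:r1}
Each vertex is claimed with probability at most $\frac19$. If $U\subseteq A_c$ has $j\in\{1,2,3\}$ vertices, then $c$ wins all of $U$ in Round~1 with probability at least $\alpha_jx_c$.
\end{lemma}

\begin{proof}
Let $\tau\le s$. Given $F$ and a pair $R'\in F$, the probability that a page with spine $R'$ claims $v$ by time $\tau$ is $(\ell_{v,R'}/z_{R'})(1-e^{-\tau})$. So $v$ is claimed by time $\tau$ with probability at most
\begin{equation}\label{eq:claim}
\sum_{R'}\frac{z_{R'}}3\cdot\frac{\ell_{v,R'}}{z_{R'}}(1-e^{-\tau})\le\frac{1-e^{-\tau}}3 .
\end{equation}
Taking $\tau=s$ proves the first statement.

Let $R=R_c$ and $\lambda=x_c/z_R$. Condition on $R\in F$ and on the clock of $c$ ringing at time $\tau\le s$. Then $c$ wins all of $U$ if the following two independent events occur.
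\begin{itemize}
\item For each $v\in U$, no other clock of $(v,R)$ rings by time $\tau$. These clocks have total rate at most $j-\lambda$, so this has probability at least $e^{-(j-\lambda)\tau}$.
\item No page with a spine $R'\ne R$ claims a vertex of $U$ by time $\tau$. We have $\Pr[R'\in F\mid R\in F]\le z_{R'}/3$, so the bound~\eqref{eq:claim} still applies to these spines. Hence this has probability at least $1-\frac j3(1-e^{-\tau})$.
\end{itemize}
The clock of $c$ has density $\lambda e^{-\lambda\tau}$. So the required probability is at least
\[
\frac{z_R}3\int_0^s\lambda e^{-j\tau}\Bigl(1-\frac j3(1-e^{-\tau})\Bigr)d\tau=\alpha_jx_c,
\]
where we substituted $b=1-e^{-\tau}$.
\end{proof}

Put $\gamma_2=\frac7{36}=\frac{567}{2916}$ and $\gamma_3=\frac29=\frac{648}{2916}$.

\begin{lemma}\label{lem:r2}
A triangle of $T_c$ with $j$ body vertices belongs to the Round~2 copy of $c$, before the cleanup, with probability at least $(1-\eta)\gamma_jx_c$.
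\end{lemma}

\begin{proof}
Let $U$ be its set of body vertices and let $R=R_c$. Let $\Lambda$ be the total rate of the Round~2 clocks of pages whose body meets $U$. By~\eqref{eq:lp}, we have $\ell_{v,R}/\zeta_R\le\ell_{v,R}+\eta$, and so
\[
\Ex[\Lambda\mid R\text{ open}]\le\sum_{v\in U}\Bigl(\frac{\ell_{v,R}}{\zeta_R}+\sum_{R'\ne R}\ell_{v,R'}\Bigr)\le j(1+\eta).
\]
By Jensen's inequality, the probability that $R$ is open and $c$ rings first among these pages is
\[
\zeta_R\,\Ex\Bigl[\frac{x_c/\zeta_R}{\Lambda}\Bigm|R\text{ open}\Bigr]\ge\frac{x_c}{j(1+\eta)}\ge(1-\eta)\frac{x_c}j .
\]
Independently, no vertex of $U$ is claimed in Round~1 with probability at least $1-j/9$. If $j=2$, the spine vertex of the triangle must also be kept, which has probability $\frac12$. The resulting factors are $\frac12\cdot\frac79\cdot\frac12=\gamma_2$ and $\frac13\cdot\frac69=\gamma_3$.
\end{proof}

\subsection{Counting Triangles and Cycles}

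A body vertex lies on at most $k+1$ edges of its page, and hence on at most $k+1$ of its triangles. Each vertex lies in the body of at most one copy. So each vertex of $Y$ costs at most $k+1$ edges and $k+1$ triangles in the cleanup, all from one copy. Also,
\begin{equation}\label{eq:Y}
(k+2)\,\Ex|Y|\le3k\Bigl(\frac23+\frac2\eta\Bigr)|z|\le\frac{9k}\eta|z| .
\end{equation}

\paragraph{Triangles:}
We have $\alpha_2+\gamma_2=\frac{809}{2916}$ and $\alpha_3+\gamma_3=\frac{843}{2916}$. By Lemmas~\ref{lem:r1} and~\ref{lem:r2}, the expected total number of triangles in the copies before the cleanup is at least $(1-\eta)\frac{809}{2916}t(x)$. Lemma~\ref{lem:glue} and~\eqref{eq:Y} now give~\eqref{eq:tri}.

\paragraph{Cycles:}
Let $J_1$ and $J_2$ be the subgraphs of $J$ that come from the two rounds. They are edge-disjoint, so $\mu(J)\ge\mu(J_1)+\mu(J_2)$. Let $q$ be the number of claimed vertices. Every end of an edge of $J_1$ is claimed or lies in $Y$, so $\mu(J_1)\ge|E(J_1)|-q-|Y|$. By Euler's formula, every drawing of $J_2$ has $\mu(J_2)+1$ faces. So by Lemma~\ref{lem:glue}, $\mu(J_2)+1$ is at least the number of triangles in the final Round~2 copies.

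Let $M_1$ be the total number of edges in the Round~1 copies, and let $M_2$ be the total number of triangles in the Round~2 copies, both before the cleanup. Then
\begin{equation}\label{eq:mu}
\mu(J)\ge M_1+M_2-q-1-(k+2)|Y| .
\end{equation}
Fix a page $c$. Let $e_j$ and $t_j$ count the members of $E_c$ and $T_c$ with exactly $j$ body vertices. Its contribution to $\Ex[M_1+M_2]$ is at least
\[
(1-\eta)\,x_c\,(\alpha_1e_1+\alpha_2e_2+\gamma_2t_2+\gamma_3t_3).
\]
A triangle counted by $t_2$ has two edges counted by $e_1$, and an edge lies on at most two faces. Hence $e_1\ge t_2$, and the last factor is at least
\[
\alpha_2|E_c|+(\alpha_1-\alpha_2+\gamma_2)t_2+\gamma_3t_3\ge\tfrac{121}{1458}|E_c|+\tfrac{631}{2916}|T_c| .
\]
Sum over $c$ and take expectations in~\eqref{eq:mu}, using $\Ex[q]\le n/9$ and~\eqref{eq:Y}. This gives~\eqref{eq:cyc}.\qed

\section{Local Search with Weights (Proof of Theorem~\ref{thm:weight})}\label{sec:local}

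Assume that $\eps<\frac12$, that all weights are positive, and that $G$ has an edge. Let $n=|V(G)|$, and take $K$ from Theorem~\ref{thm:dec}.

\paragraph{Cells and states:}
A \emph{cell} consists of a center $u$, a set $A\subseteq V(G)\setminus\{u\}$ with $1\le|A|\le K$, and a planar subgraph $B$ of $G$ on $A\cup\{u\}$. Its \emph{star} is the set of pairs $\{ua:a\in A\}$, which need not be edges of $G$. Its \emph{potential} is the weight of the edges of $B$ at $u$, plus half the weight of the other edges of $B$.

A \emph{state} is a family of cells whose stars are pairwise edge-disjoint and together form a forest $T$. Let $\Phi$ be the sum of their potentials, and let $C$ be the union of their graphs. Within a component of $T$, we can order the stars so that each one after the first meets the union of the earlier ones in exactly one vertex. Hence $C$ is a planar $(K+1)$-cactus, the graphs of the cells are edge-disjoint, and $\Phi\le w(C)$.

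\paragraph{Moves and prices:}
To \emph{drop} a pair $ua$ from the star of a cell with center $u$, delete $a$ from that cell, and discard the cell if $A$ becomes empty. The \emph{price} $\pi(ua)$ is the weight of the edge $ua$ if it is in $B$, plus half the weight of the other edges of $B$ at $a$. Dropping a set $D\subseteq T$ lowers $\Phi$ by at most $\pi(D)$. Each edge of $C$ is either charged fully to one pair or split between two, so
\begin{equation}\label{eq:price}
\pi(T)=w(C).
\end{equation}
A \emph{move} drops at most $K$ pairs and adds one cell, so that the result is again a state.

\paragraph{The algorithm:}
Start with one cell consisting of a heaviest edge, of weight $w_{\max}$. While some move multiplies $\Phi$ by more than $1+\eps/n$, make it. Then output $C$. There are polynomially many moves to test, and $w_{\max}\le\Phi\le3nw_{\max}$ throughout. So the running time is polynomial.

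\begin{lemma}\label{lem:target}
For every planar subgraph $H$ of $G$ there is a state of potential at least $\frac{1-\eps}2w(H)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:dec} to $H$. If a part $A_i$ has anchors, let $u$ be the one with the larger edge weight to $A_i$, and take the cell with center $u$ and graph $H[A_i\cup\{u\}]$. If it has no anchors and $|A_i|\ge2$, take the graph $H[A_i]$ with any of its vertices as center. The remaining parts own no edges. Each cell has potential at least half the weight owned by its part. The leaves of the star of $A_i$ lie in no earlier star, so the stars are edge-disjoint and form a forest.
\end{proof}

The next lemma is a standard matroid exchange property (compare~\cite{GM,TZ}). We include a proof. A sum of sets of pairs denotes the multigraph in which repeated pairs become parallel edges.

\begin{lemma}\label{lem:exchange}
Let $T$ and $S=S_1+\dots+S_r$ be forests, and let $\pi\ge0$ be prices on $T$. There are sets $D_i\subseteq T$ with $|D_i|\le|S_i|$ such that each $S_i+(T\setminus D_i)$ is a forest and $\sum_i\pi(D_i)\le\pi(T)$.
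\end{lemma}

\begin{proof}
Start from $S_i$ and scan $T$ by nonincreasing price, adding each pair that closes no cycle. Let $D_i$ be the set of rejected pairs. Then $|D_i|=\mu(S_i+T)\le|S_i|$. For $\theta\ge0$, the set $T_\theta=\{f\in T:\pi(f)>\theta\}$ is a prefix of the scan, so $|D_i\cap T_\theta|=\mu(S_i+T_\theta)$.

The cycle spaces of the graphs $S_i+T_\theta$ are independent subspaces of the cycle space of $S+T_\theta$. Indeed, suppose that vectors, one from each space, sum to zero. The $i$th vector must vanish on $S_i$, so it is supported on the forest $T_\theta$ and is zero. Therefore
\[
\sum_i|D_i\cap T_\theta|\le\mu(S+T_\theta)\le|T_\theta|,
\]
where the last step uses that $S$ is a forest. Integrating over $\theta\ge0$ proves the lemma.
\end{proof}

Let $H$ be an optimal solution. Let the state from Lemma~\ref{lem:target} have cells with stars $S_1,\dots,S_r$ and potentials $\varphi_1,\dots,\varphi_r$, where $r\le n$. Apply Lemma~\ref{lem:exchange} to these stars and to the forest and prices of the final state. For each $i$, dropping $D_i$ and adding the $i$th cell is a move. Since the algorithm has stopped, $\varphi_i-\pi(D_i)\le\eps\Phi/n$. Summing over $i$ and using~\eqref{eq:price} gives
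\[
\frac{1-\eps}2\,w(H)\le\sum_i\varphi_i\le\pi(T)+\eps\Phi\le(1+\eps)\,w(C).
\]
Hence $w(C)\ge(\frac12-\eps)w(H)$.\qed

\section{On the Strength of Our Results}\label{sec:strength}

\subsection{The Extremal Bound is Tight}

Let $G$ be the plane graph formed by a cycle of length $r\ge4$ and two vertices $u,v$, one on each side, joined to every vertex of the cycle. Then $f_3(G)=2r$, and each face contains exactly one edge of the cycle. Let $C\subseteq G$ be a $k$-cactus. If $C$ contains both faces at an edge of the cycle, then this edge lies in a block of $C$ that contains $u$ and $v$. There is at most one such block, and it has at most $k$ edges of the cycle. So $\beta_k(G)\le r+k=\frac12f_3(G)+k$. Letting $r$ grow completes the proof of Theorem~\ref{thm:ext}.

\subsection{Bounded Blocks Cannot Pass One Half for MPS}

Let $C$ be a $k$-cactus in the planar graph $K_{2,r}$. If two or more vertices of the side of size $r$ have degree $2$ in $C$, then they all lie in one block. So $C$ has at most $r+k$ of the $2r$ edges. The constant $\frac12$ in Theorem~\ref{thm:weight} is therefore optimal among algorithms that output a $k$-cactus for a fixed $k$, whatever their running time. The algorithm of Theorem~\ref{thm:main} avoids this limit because arbitrarily many pages may share a spine in Round~1.

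\section{Conclusions and Open Problems}

Blocks of bounded size capture half of the triangular faces of a plane graph in the limit, against one sixth for triangular cacti. The same structure gives the ratios $0.277$ for MPT, $0.523$ for MPS, and $\frac12-\eps$ for weighted MPS.

We have no reason to think that the first two constants are optimal. Round~1 restricts the spines to a forest, although the gluing argument works for any planar spine graph. Can a denser spine graph be sampled with comparable control of correlations? Can the ratio $\frac12$ be passed with weights? It would also be interesting to determine the best constant in Theorem~\ref{thm:ext} for each small $k$, starting with $k=4$, since this could lead to practical algorithms.

\begin{thebibliography}{99}

\bibitem{ABDR} I.~Abraham, M.~Babaioff, S.~Dughmi, and T.~Roughgarden. Combinatorial auctions with restricted complements. In \emph{EC}, 2012. arXiv:1205.4104.

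\bibitem{BKN} J.~Babu, A.~Khoury, and I.~Newman. Every property of outerplanar graphs is testable. In \emph{APPROX/RANDOM}, 2016.

\bibitem{BNS} N.~Buchbinder, J.~Naor, and R.~Schwartz. Simplex partitioning via exponential clocks and the multiway cut problem. In \emph{STOC}, 2013.

\bibitem{CFFK} G.~C\u{a}linescu, C.~G. Fernandes, U.~Finkler, and H.~Karloff. A better approximation algorithm for finding planar subgraphs. \emph{J. Algorithms}, 27(2):269--302, 1998.

\bibitem{CFKZ} G.~C\u{a}linescu, C.~G. Fernandes, H.~Karloff, and A.~Zelikovsky. A new approximation algorithm for finding heavy planar subgraphs. \emph{Algorithmica}, 36(2):179--205, 2003.

\bibitem{spruce} G.~C\u{a}linescu, C.~G. Fernandes, H.~Kaul, and A.~Zelikovsky. Maximum series-parallel subgraph. \emph{Algorithmica}, 63:137--157, 2012.

\bibitem{CU} G.~C\u{a}linescu and S.~Uniyal. Local optimization algorithms for maximum planar subgraph. In \emph{ESA}, LIPIcs 308, 38:1--38:18, 2024.

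\bibitem{CS} P.~Chalermsook and A.~Schmid. Finding triangles for maximum planar subgraphs. In \emph{WALCOM}, 373--384, 2017.

\bibitem{CSU} P.~Chalermsook, A.~Schmid, and S.~Uniyal. A tight extremal bound on the Lov\'asz cactus number in planar graphs. In \emph{STACS}, LIPIcs 126, 19:1--19:14, 2019. arXiv:1804.03485.

\bibitem{CVZ} C.~Chekuri, J.~Vondr\'ak, and R.~Zenklusen. Dependent randomized rounding for matroid polytopes and applications. arXiv:0909.4348. Conference version: Dependent randomized rounding via exchange properties of combinatorial structures, \emph{FOCS}, 2010.

\bibitem{GM} C.~Greene and T.~L. Magnanti. Some abstract pivot algorithms. \emph{SIAM J. Appl. Math.}, 29(3):530--539, 1975.

\bibitem{KPR} P.~Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 682--690, 1993.

\bibitem{KT} J.~Kleinberg and \'E.~Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM}, 49(5):616--639, 2002.

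\bibitem{Lov} L.~Lov\'asz. Matroid matching and some applications. \emph{J. Combin. Theory Ser. B}, 28(2):208--236, 1980.

\bibitem{PY} P.~Peng and K.~Yu. Testing induced-subgraph freeness in outerplanar graphs under the random-neighbor oracle. arXiv:2609.39656, 2026.

\bibitem{TZ} V.~Traub and R.~Zenklusen. Local search for weighted tree augmentation and Steiner tree. In \emph{SODA}, 2022. arXiv:2107.07403.

\end{thebibliography}

\end{document}
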